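\documentclass[final,1p,times,authoryear]{elsarticle}
\usepackage{amsmath,amsthm,thmtools,amssymb}
\usepackage{hyperref}

\newcommand{\K}{\mathbb{K}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\adeg}{adeg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}

\declaretheoremstyle[notefont=\bfseries,notebraces={}{},bodyfont=\itshape,
headpunct={.},postheadspace=1em]{restated}
\declaretheorem[style=restated,numbered=no,name=Theorem]{thm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{frontmatter}

\title{Optimal degree bounds for polynomial ideal membership}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\dots,f_s$ be polynomials of degree at most $d$ in $n\geq 3$ variables over a field, and let $F_j$ be the Fibonacci numbers. Every $f\in(f_1,\dots,f_s)$ is shown to have a representation of degree at most $\deg f+(5d)^{F_{n+1}}$, and over every field of positive characteristic we construct examples that require degree of order $d^{F_{n+1}}$. This determines the order of growth in $d$ of the best bound in the theorem of Hermann (1926). If the projective zero set has dimension $r$, the optimal exponent is $(n-r)F_{r+1}+F_r$. We also find the optimal exponents for linear systems and for arithmetic degrees.
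\end{abstract}

\end{frontmatter}

\section{Introduction}

A polynomial $f$ belongs to the ideal $(f_1,\dots,f_s)$ of $S=\K[x_1,\dots,x_n]$ if $f=\sum a_if_i$ for some $a_i\in S$. Once the degrees of the $a_i$ are bounded, membership becomes a problem of linear algebra over $\K$. Write $\rd(f)$ for the \textit{representation degree} of $f$, the least possible value of $\max_i\deg(a_if_i)$. The first bound is due to \citet{hermann}; the explicit form below can be found in \citet{aschenbrenner}.

\begin{theorem}[\citet{hermann}]\label{hermann}
There is a number $\beta(n,d)$, independent of the field, such that whenever $f\in(f_1,\dots,f_s)$ and all these polynomials have degree at most $d$, one can choose $\deg a_i\leq\beta(n,d)$. One may take $\beta(n,d)=(2d)^{2^n}$.
\end{theorem}

\citet{mayrmeyer} showed that $\beta(n,d)$ must be doubly exponential in $n$. Their examples, in the version of \citet{bayerstillman}, need degree about $d^{2^{n/10}}$. \citet{yap} raised the exponent of $d$ to $(\sqrt2)^{\,n-o(n)}$, and \citet{lazard77,lazard92} lowered the base in the upper bound from $2$ to $\sqrt3$. These results leave open the true order of growth.

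More is known under additional hypotheses. For $f=1$ the sharp exponent is $n$ \citep{kollar}, and for complete intersections the bound is singly exponential \citep{dfgs}. For the related problem of Gr\"obner basis degrees in dimension $r$, \citet{mayrritscher} and \citet{liang} gave bounds with exponent of order $(n-r)^22^r$.

We determine the exponent in Theorem \ref{hermann}. Let $F_0=0$, $F_1=1$ and $F_{j+1}=F_j+F_{j-1}$. The degree of a vector in $S^m$ is the largest degree of its entries, and $\rd$ is defined for vectors as above. In the following statements $\gamma$ is a positive constant depending only on $n$ and the characteristic.

\begin{thm}[\ref{mainA}]
Let $n\geq3$ and let $f_1,\dots,f_s\in S^m$ have degree at most $d$. Every nonzero $f\in\sum Sf_i$ satisfies
\[
\rd(f)\leq\deg f+(5md)^{F_{n+1}}.
\]
If $\operatorname{char}\K>0$, then for all $m,d\geq 1$ there are examples with $\deg f\leq d$ and $\rd(f)\geq\gamma\,(md)^{F_{n+1}}$.
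\end{thm}

\begin{thm}[\ref{mainB}]
Let $1\leq r\leq n-2$ and $e=(n-r)F_{r+1}+F_r$. Let $f_1,\dots,f_s\in S$ have degree at most $d$, and suppose their homogenizations define a subscheme of $\mathbb{P}^n$ of dimension at most $r$. Every nonzero $f\in(f_1,\dots,f_s)$ satisfies
\[
\rd(f)\leq\deg f+\big((n-r+3)d\big)^{e}.
\]
If $\operatorname{char}\K>0$, then for all $d\geq1$ there are such examples with $\dim S/(f_1,\dots,f_s)=r$, $\deg f\leq d$ and $\rd(f)\geq\gamma\,d^{e}$.
\end{thm}

Thus for each $n\geq 3$ the least admissible $\beta(n,d)$ has order $d^{F_{n+1}}$. For $n=3,4,5,6$ this is $d^3,d^5,d^8,d^{13}$, and the base of the second exponent is the golden ratio.

We prove two further results. \citet{bayermumford} observed that B\'ezout's inequality fails when embedded components are counted; see \citet{liangrad} for upper bounds. Corollary \ref{mainC} shows that the correct replacement for $d^k$ in codimension $k$ is $d^{F_{k+1}}$. Theorem \ref{mainD} treats ideals of Krull dimension $r$ with no assumption at infinity, and finds the exponent within a factor of two.

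All upper bounds hold over every field. The examples use the Frobenius map, and we do not know whether the same exponents are optimal when only fields of characteristic zero are allowed.

The paper is organized as follows. In Sections 3 and 4 we eliminate the variables one at a time, as Hermann does. That two variables can be controlled by minors of the same degree goes back to \citet{lazard77}. We make these double steps overlap, so that each variable is controlled by the linear system obtained two steps earlier. This gives a Fibonacci recursion. To start it in large codimension we use a regular sequence in the zeroth Fitting ideal, following \citet{liang}.

Sections 5--7 contain the examples. As in \citet{mayrmeyer} and \citet{yap}, each stage produces high powers of the variables for use at the next stage. The stages are written as linear equations with auxiliary unknowns. Since the $Q$th power of a form has as many terms as the form itself when $Q$ is a power of the characteristic, one variable per stage is enough. At the end we collect the whole multiplicity of the construction in the nilpotency index of a single variable. Section 8 deals with Krull dimension.

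\section{Preliminaries}

\subsection{Notation}

Let $R=\K[x_0,\dots,x_n]$ with its standard grading. The basis vectors of $R^m$ have degree $0$, and $m,d\geq1$. For background we refer to \citet{eisenbud}.

Fix an integer $c\geq2$ and define
\[
\sigma_k=k\quad(1\leq k\leq c+1),\qquad \sigma_{k+1}=\sigma_k+\sigma_{k-1}\quad(k\geq c+1).
\]
Put $\nu_k=1$ for $1\le k\leq c$ and $\nu_k=\sigma_{k-1}$ for $k>c$. The sequence $\nu_k$ is nondecreasing, and
\begin{equation}\label{sigma}
\sigma_{k+1}=1+\nu_1+\cdots+\nu_k,\qquad \sigma_{c+r}=cF_{r+1}+F_r.
\end{equation}
For $c=2$ we have $\sigma_k=F_{k+1}$.

\subsection{Homogenization}

For a nonzero $f\in S^m$ let $f^h\in R^m$ be its homogenization, of degree $\deg f$.

\begin{lemma}\label{homog}
Let $M=R^m/\sum Rf_i^h$. If $x_0^N$ annihilates the $x_0$-power torsion of $M$, then $\rd(f)\leq\deg f+N$ for every nonzero $f\in\sum Sf_i$.
\end{lemma}

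\begin{proof}
Homogenizing any representation shows that the class of $f^h$ is $x_0$-power torsion. So $x_0^Nf^h$ is a homogeneous combination of the $f_i^h$. Set $x_0=1$.
\end{proof}

\subsection{Arithmetic degree}

Let $M$ be a finitely generated graded $R$-module, and let $D^k(M)$ be its largest submodule of codimension at least $k$. For $1\leq k\leq n$, the \textit{arithmetic degree of $M$ in codimension $k$} is
\[
\adeg^k(M)=\sum_{\operatorname{ht}\mathfrak p=k}\operatorname{length}\big(D^k(M)_{\mathfrak p}\big)\deg(R/\mathfrak p).
\]
It counts the components of codimension $k$, embedded or not, with their multiplicities. The coefficient of $z^{n-k}/(n-k)!$ in the Hilbert polynomial of $D^k(M)$ equals $\adeg^k(M)$.

Extending $\K$ does not change representation degrees and cannot decrease arithmetic degrees. For the upper bounds we therefore assume that $\K$ is algebraically closed.

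\subsection{General linear forms}

For a subspace $V\subseteq R_1$, let $\K[V]$ be the subring it generates. The first Koszul homology of $M$ on a basis of $V$ is
\[
H_1(V;M)=\Tor_1^R(M,R/VR)=\Tor_1^{\K[V]}(M,\K).
\]
Its nonzero degrees are the degrees of the minimal relations of $M$ over $\K[V]$. Here $M$ need not be finitely generated over $\K[V]$.

\begin{lemma}\label{generic}
The Grassmannian of subspaces $V\subseteq R_1$ of codimension $k$ has a dense open subset $\Omega_k$ on which the Hilbert function of $H_1(V;M)$ is constant.
\end{lemma}

\begin{proof}
Over an affine chart $\operatorname{Spec}O$, form the Koszul complex of $M\otimes_\K O$ on a universal basis. By generic freeness \citep[Theorem 14.4]{eisenbud}, after shrinking the chart the cokernels of its differentials are free over $O$. The ranks of the differentials are then constant in every degree.
\end{proof}

\subsection{Fitting ideal}

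\begin{lemma}\label{fitting}
Let $M\neq0$ be a quotient of $R^m$ by homogeneous elements of degree at most $d$, and let $k\leq\codim M$. For general $V$ of codimension $k$, the module $H_1(V;M)$ vanishes in degrees greater than $d+k(md-1)$.
\end{lemma}

\begin{proof}
The zeroth Fitting ideal of $M$ is generated in degrees at most $md$, annihilates $M$, and has height $\codim M$ \citep[Proposition 20.7]{eisenbud}. As in \citet[\S2.4]{liang}, it contains a regular sequence of $k$ forms of degree $md$. The quotient $A$ of $R$ by this sequence is free over $\K[V]$ for general $V$, with a basis in degrees at most $k(md-1)$. The given relations present $M$ over $A$, and hence give a presentation over $\K[V]$ in the required degrees.
\end{proof}

\section{Eliminating the variables}

We keep track of three numbers attached to a presentation.

\begin{definition}
A graded module over a standard graded polynomial ring has \textit{type $(w,d,N)$} if it is the cokernel of a homogeneous map $\phi\colon E_1\to E_0$ of finite free modules such that $E_0$ has rank at most $w$, the entries of $\phi$ have degree at most $d$, and the bases of $E_0$ and $E_1$ lie in degrees $0,\dots,N-1$.
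\end{definition}

The first lemma removes one variable. It does not increase the degrees of the entries.

\begin{lemma}\label{truncate}
Let $L$ have type $(w,d,N)$ over $P[x]$, and suppose $\Tor_1^{P}(L,\K)$ vanishes in degrees $\geq N$. As a graded $P$-module, $L$ is the direct sum of a free module and a module of type $(wN,d,N)$.
\end{lemma}

\begin{proof}
Let $E_i'\subseteq E_i$ be the $P$-submodule generated by the elements of degree less than $N$. It is free on the elements $x^ae$, where $e$ is a basis vector and $a+\deg e<N$. The map $\phi$ restricts to $E_1'\to E_0'$, and the entries of the restriction are coefficients of powers of $x$ in the entries of $\phi$. So its cokernel $L'$ has type $(wN,d,N)$.

The minimal relations of $L$ over $P$ have degree less than $N$, so they involve only generators of degree less than $N$. Thus $L=L''\oplus E$, where $L''$ has generators and relations in degrees less than $N$, and $E$ is free and generated in degrees $\geq N$. The natural map $L'\to L$ has image $L''$ and is bijective in degrees less than $N$. Let $Y$ be its kernel. The exact sequence $\Tor_1^P(L'',\K)\to Y\otimes_P\K\to L'\otimes_P\K$ shows that $Y$ is generated in degrees less than $N$. Hence $Y=0$.
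\end{proof}

The second lemma supplies the hypothesis of the first, up to two variables in advance.

\begin{lemma}\label{twostep}
Let $L$ have type $(w,d,N)$ over a polynomial ring $P$, and let $i\in\{1,2\}$. For general $V\subseteq P_1$ of codimension $i$, the module $H_1(V;L)$ vanishes in degrees $\geq N-1+3wd$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ has rank $\rho\geq1$. Fix $\rho$ linearly independent rows; they define the same kernel $Z$ as $\phi$. Write their maximal minors as $g\delta_J$, where $J$ runs over sets of $\rho$ columns and $g$ is the greatest common divisor. The forms $\delta_J$ have degree at most $wd$ and no common factor. By Cramer's rule, each set $J'$ of $\rho+1$ columns gives a homogeneous element
\[
z_{J'}=\sum_{j\in J'}\pm\,\delta_{J'\setminus\{j\}}\,e_j\in Z
\]
of degree at most $N-1+wd$.

Use bars for reduction modulo $V$, so that $\bar P$ has $i$ variables. The common zeros of the $\delta_J$ have codimension at least two. For general $V$, therefore, $\bar g\neq0$ and the $\bar\delta_J$ have no common projective zero. They generate an ideal containing all forms of degree $2wd$.

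We have $H_1(V;L)=\ker\bar\phi/\im Z$, so this module is a quotient of $\ker\bar\phi/Z'$, where $Z'$ is generated by the $\bar z_{J'}$. Let $z\in\ker\bar\phi$ and $\bar\delta_J\neq0$. Subtracting from $\bar\delta_Jz$ suitable multiples of the $\bar z_{J\cup\{j\}}$, $j\notin J$, leaves an element of $\ker\bar\phi$ supported on $J$. It is zero because $\bar g\bar\delta_J\neq0$. Hence all forms of degree $2wd$ annihilate $\ker\bar\phi/Z'$.

Since $i\leq2$, the module $\ker\bar\phi$ is free. Its submodule $Z'$ has full rank and is generated in degrees at most $N-1+wd$, so no basis vector of $\ker\bar\phi$ has larger degree. The lemma follows.
\end{proof}

\section{Bounding the arithmetic degrees}

In this section $M\neq0$ is a quotient of $R^m$ by homogeneous elements of degree at most $d$. We assume that
\begin{equation}\label{hyp}
c=2\qquad\text{or}\qquad\codim M\geq c,
\end{equation}
so the case $c=2$ covers all modules. Put
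\[
\Delta=(c+3)md,\qquad N_0=d+1,\qquad N_k=\Delta^{\nu_k},\qquad w_k=mN_1\cdots N_k.
\]
By \eqref{sigma} we have $w_kd\leq\Delta^{\sigma_{k+1}}/5$ for all $k\geq0$. The flag variety is irreducible, so we can fix a flag $R_1=V_0\supset V_1\supset\cdots\supset V_n$ with $V_k\in\Omega_k$ for every $k$.

\begin{lemma}\label{tower}
For $0\leq k\leq n$, the graded $\K[V_k]$-module $M$ is the direct sum of a free module and a module $M_k$ of type $(w_k,d,N_k)$.
\end{lemma}

\begin{proof}
Take $M_0=M$, and suppose $M_j$ has been found for $j<k$. A free summand has no first Koszul homology, so $H_1(V;M)=H_1(V;M_j)$ whenever $V\subseteq V_j$. By Lemma \ref{truncate} applied to $M_{k-1}$, it suffices to show that $H_1(V_k;M)$ vanishes in degrees $\geq N_k$. By Lemma \ref{generic} we may check this for any one $V\in\Omega_k$.

For $k\leq2$ apply Lemma \ref{twostep} to $M$, and for $3\leq k\leq c$ apply Lemma \ref{fitting}. Let $k>c$. The members of $\Omega_k$ contained in $V_{k-2}$ form an open subset of the Grassmannian of codimension two subspaces of $V_{k-2}$. It is nonempty, as it contains $V_k$. So Lemma \ref{twostep}, applied to $M_{k-2}$, gives a $V\in\Omega_k$ for which $H_1(V;M)$ vanishes from degree
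\[
N_{k-2}+3w_{k-2}d\leq\Delta^{\nu_{k-2}}+\tfrac35\Delta^{\sigma_{k-1}}\leq N_k
\]
on. The last inequality holds because $\nu_{k-2}<\sigma_{k-1}=\nu_k$ and $\Delta\geq5$.
\end{proof}

\begin{theorem}\label{upper}
Assume \eqref{hyp} and let $n\geq1$.
\begin{enumerate}
\item $\adeg^k(M)\leq\Delta^{\sigma_k}/5$ for $1\leq k\leq n$.
\item The $x_0$-power torsion of $M$ is annihilated by $x_0^N$ with $N=\Delta^{\sigma_n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $P=\K[V_{k-1}]$, a ring in $n+2-k$ variables. The Hilbert function of $D^k(M)$ grows more slowly than that of $P$, so $D^k(M)$ is $P$-torsion. It therefore lies in the torsion submodule of $M_{k-1}$. By the Smith normal form at the height one primes of $P$, the multiplicity of that submodule in codimension one is the degree of the greatest common divisor of the largest nonvanishing minors of a presentation matrix. This is at most $w_{k-1}d$. Comparing Hilbert polynomials gives (1).

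(2) Let $T$ be the $x_0$-power torsion and $T^k=T\cap D^k(M)$, so $T^1=T$. For $k\leq n$ put $a_k=\adeg^k(M)$. At a prime of height $k$, the localization of $T^k$ has length at most $a_k$, and $x_0$ acts nilpotently on it. Hence $x_0^{a_k}T^k\subseteq T^{k+1}$.

The module $T^{n+1}$ has finite length, so it lies in the torsion submodule of $M_n$. As $\K[V_n]$ has one variable, that submodule is concentrated in degrees $0,\dots,N_n-1$. Thus $x_0^{N_n}T^{n+1}=0$. For $n\geq2$ we have $\nu_n<\sigma_n$, and so
\[
a_1+\cdots+a_n+N_n\leq\tfrac14\Delta^{\sigma_n}+\Delta^{\nu_n}\leq\Delta^{\sigma_n}.
\]
For $n=1$, Lemma \ref{twostep} allows us to replace $N_1$ by $4md$, while $a_1\leq md$. The sum is again at most $\Delta$.
\end{proof}

\section{Definable algebras}

In Sections 5--7, $\K$ is any field of characteristic $p>0$, and $2\leq c\leq n-1$. All objects depend on a parameter $q$, which runs over the sufficiently large powers of $p$. \textit{Bounded} means bounded independently of $q$. A polynomial is \textit{short} if it has a bounded number of terms and degree $O(q)$. For a constant $C_0$ put
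\[
\mathfrak q=(x_1^{C_0q},\dots,x_c^{C_0q}),\qquad B=S/\mathfrak q.
\]
The following is a quantitative form of the positive primitive definability used in the model theory of modules \citep{prest}.

\begin{definition}\label{definable}
A submodule of $B^k$, with $k$ bounded, is \textit{definable} if it has the form $\{v: hv\in\im\psi\}$ for matrices $h,\psi$ over $B$ of bounded size with short entries.

Let $A$ be a $B$-algebra with a chosen bounded list $1=e_1,\dots,e_k$ of module generators. A submodule of $A^l$ is \textit{definable} if its preimage in $B^{kl}$ is definable. The algebra $A$ is \textit{definable} if its zero ideal is. An element $a\in A$ is \textit{available} if $\{(v,av):v\in A\}$ is definable.
\end{definition}

An available element may have very large degree. Only the equations describing multiplication by it must be short.

\begin{lemma}\label{closure}
Let $A$ be a definable algebra.
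\begin{enumerate}
\item Short polynomials are available, and so are sums and products of boundedly many available elements.
\item Given a homogeneous linear system over $A$ of bounded size with available coefficients, every coordinate projection of its solution set is definable.
\item If $\mathfrak a$ is a definable ideal, then $A/\mathfrak a$ is definable and available elements remain available. This applies when $\mathfrak a$ is generated by boundedly many available elements.
\item If $\pi\in A[W]$ is monic of bounded degree with available coefficients, then $A[W]/(\pi)$ is definable. In it, $W$ and all available elements of $A$ are available.
\end{enumerate}
\end{lemma}

\begin{proof}
The definable submodules over $B$ are exactly the projections of solution sets of homogeneous linear systems of bounded size with short coefficients. So we may impose boundedly many definable conditions at once and then forget some unknowns. A linear equation over $A$ with short coefficients says that a certain vector lies in the preimage of $0$, which is a definable condition. A term $av$ with $a$ available is handled by a new unknown $v'$ and the condition $v'=av$. This proves (1) and (2). For (3), replace equality by congruence modulo $\mathfrak a$. For (4), use the generators $e_iW^j$ with $j<\deg\pi$; then $W$ acts by the companion matrix of $\pi$.
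\end{proof}

The next lemma recovers the coefficients of a binary form $g$ from multiplication by two multiples of $g$. It holds in any characteristic.

\begin{lemma}\label{extract}
Let $\omega,\zeta$ be a regular sequence in a Noetherian ring $\Lambda$, and put $\n=(\omega,\zeta)$. Let
\[
g=\sum_{i=0}^{\mu}u_i\,\omega^{\mu-i}\zeta^i,\qquad u_0=1,\quad u_i\in\Lambda,
\]
and let $\bar\Lambda=\Lambda/\mathfrak b$ with $\mathfrak b\subseteq\n^{2\mu+4}$. Then $\n\bar\Lambda$ and the modules
\[
G_j=\{(v,v')\in\bar\Lambda^2: v'-u_jv\in\n\bar\Lambda\}
\]
are projections of solution sets of homogeneous linear systems over $\bar\Lambda$. The sizes of these systems depend only on $\mu$, and their coefficients lie in $\{0,\pm1,\pm\omega g,\pm\zeta g\}$.
\end{lemma}

\begin{proof}
The associated graded ring of $\n$ is the polynomial ring over $\Lambda/\n$ in the initial forms of $\omega,\zeta$ \citep[Theorem 16.2]{matsumura}. The initial form of $g$ is monic in $\omega$, so it is a nonzerodivisor. Hence $gb\in\mathfrak b$ implies $b\in\n^{\mu+4}$.

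Call $(b_0,\dots,b_l)\in\Lambda^{l+1}$ an \textit{$l$-chain} if
\[
\zeta g\,b_{i-1}\equiv\omega g\,b_i\pmod{\mathfrak b}\qquad(1\leq i\leq l).
\]
Every $v\in\Lambda$ gives the \textit{standard} chain $(\omega^{l-i}\zeta^iv)_i$. We claim that for $l\leq\mu+2$, every $l$-chain satisfies
\begin{equation}\label{value}
b_i\equiv\omega^{l-i}\zeta^iv\pmod{\n^{l+1}}\qquad(0\leq i\leq l)
\end{equation}
for a unique $v\in\Lambda/\n$, which we call its \textit{value}. Indeed, $\zeta b_{i-1}-\omega b_i\in\n^{l+2}$. If all $b_i$ lie in $\n^e$ with $e\leq l$, their classes $b_i^*$ in $\n^e/\n^{e+1}$ therefore satisfy $\omega^ib_i^*=\zeta^ib_0^*$ in the graded ring. In particular $\omega^l$ divides $b_0^*$. For $e<l$ all $b_i^*$ vanish and we can increase $e$. For $e=l$ we obtain \eqref{value}.

It follows that $\n$ is the set of sums $b_0+b_1'$, where $b$ and $b'$ are $1$-chains. This proves the assertion about $\n\bar\Lambda$.

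A \textit{witness} for $v\in\Lambda$ is a list of $(\mu+1)$-chains $b^{(0)},\dots,b^{(\mu)}$ such that
\[
b^{(0)}_0+b^{(1)}_1+\cdots+b^{(\mu)}_\mu\equiv\omega g\,v\pmod{\mathfrak b}.
\]
The standard chains of $u_0v,\dots,u_\mu v$ form a witness. Conversely, comparing coefficients in $\n^{\mu+1}/\n^{\mu+2}$ shows that in every witness the value of $b^{(i)}$ is the class of $u_iv$.

Consider the following condition on $(v,v')$: there exist $v''$ with $v'-v''\in\n$, a witness $b$ for $v$ and a witness $\tilde b$ for $v''$, such that $\tilde b^{(0)}\equiv b^{(j)}$ modulo $\mathfrak b$. Comparing values shows that it implies $v'\equiv u_jv$ modulo $\n$. The converse follows by taking $v''=u_jv$ and standard witnesses. So the condition defines $G_j$, and it is a system of the required form.
\end{proof}

\section{The Frobenius step}

\begin{definition}
Let $1\leq a_1\leq\cdots\leq a_j\leq D$ be integers. We say that $(a_1,\dots,a_j;D)$ is \textit{reached at $x_k$} if for every integer $C\geq1$ there are a constant $C_0$ and, for all large $q$, a definable $B$-algebra $A$ with the following properties.
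\begin{enumerate}
\item The structure map makes $A$ a free module of finite positive rank over
\[
A_0=\K[x_k,\dots,x_n]\big/\big(x_k^{Cq^{a_1}},\dots,x_{k+j-1}^{Cq^{a_j}}\big).
\]
\item The elements $x_i^{q^e}$ with $k\leq i\leq n$ and $0\leq e\leq D$ are available in $A$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{step}
Suppose $(a_1,\dots,a_j;D)$ is reached at $x_k$, where $j\geq2$ and $k\leq n-2$.
\begin{enumerate}
\item If $j\geq3$, then $(a_2,\dots,a_j;D+a_1)$ is reached at $x_{k+1}$.
\item If $j=2$, then $(a_2,D+a_1;D+a_1)$ is reached at $x_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $j=2$, put $a_3=D+a_1$. In both cases let
\[
Q=q^{a_1},\qquad y=x_k,\qquad X=x_{k+1}^{q^{a_2-a_1}},\qquad Z=x_{k+2}^{q^{a_3-a_1}}.
\]
Let $u_0=1$, and let $u_1,\dots,u_\mu$ list the monomials $x_i^{q^e}$ with $i>k$ and $0\leq e\leq D$. Given $C$, put $\kappa=3C(\mu+1)$ and $C'=(2\mu+4)\kappa$. Take $A$ and $A_0$ from the hypothesis for the constant $C'$. The elements $y,X,Z,y^Q,X^Q$ and all $u_i$ are available in $A$.

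Introduce a variable $W$ and set
\[
\omega=W^{3C},\qquad\zeta=Z^{3C},\qquad g=\sum_{i=0}^\mu u_i\,\omega^{\mu-i}\zeta^i.
\]
The polynomial $\omega g-X^\kappa$ is monic of degree $\kappa$ in $W$. Define
\[
\Lambda_0=\K[x_{k+1},\dots,x_n]\big/\big(x_{k+i-1}^{C'q^{a_i}}:4\leq i\leq j\big),\qquad
\Lambda=\Lambda_0[W]/(\omega g-X^\kappa),
\]
and let $y$ act on $\Lambda$ as $\zeta g$. Let $\mathfrak b\subseteq\Lambda$ be generated by $y^{C'Q}$ and $X^{C'Q}$, together with $Z^{C'Q}$ if $j\geq3$. Then
\[
\Lambda/\mathfrak b=A_0[W]/(\omega g-X^\kappa,\;y-\zeta g).
\]
So $\bar A=A[W]/(\omega g-X^\kappa,\;y-\zeta g)$ is free of finite positive rank over $\Lambda/\mathfrak b$. It is definable by Lemma \ref{closure}.

Since $\Lambda$ is free over $\Lambda_0$, the element $X^\kappa$ is a nonzerodivisor on $\Lambda$, and so is its divisor $W$. Also $Z$ is a nonzerodivisor on $\Lambda/(W)=\Lambda_0/(X^\kappa)$. Thus $W,Z$ is a regular sequence, and so is $\omega^Q,\zeta^Q$ \citep[Theorem 16.1]{matsumura}. Put $\n=(\omega^Q,\zeta^Q)$. Because $Q$ is a power of $p$, in $\Lambda$ we have
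\begin{equation}\label{frob}
g^Q=\sum_{i=0}^\mu u_i^Q\,(\omega^Q)^{\mu-i}(\zeta^Q)^i,\qquad
\omega^Qg^Q=X^{\kappa Q},\qquad\zeta^Qg^Q=y^Q.
\end{equation}
The elements $y^Q$, $X^{\kappa Q}$ and $Z^{\kappa Q}$ lie in $\n$, so $\mathfrak b\subseteq\n^{2\mu+4}$.

Apply Lemma \ref{extract} to $\omega^Q,\zeta^Q,g^Q$. By \eqref{frob}, the coefficients of the resulting systems are available in $\bar A$. As $\bar A$ is free over $\Lambda/\mathfrak b$, the same systems over $\bar A$ define $\n\bar A$ and the modules $\{(v,v'):v'-u_i^Qv\in\n\bar A\}$. Hence $\bar A/\n\bar A$ is definable, and all $u_i$ and $u_i^Q$ are available in it. Since $a_1\leq D$, these include every $x_i^{q^e}$ with $i>k$ and $0\le e\leq D+a_1$.

It remains to restore freeness. Let $\mathfrak c\subseteq\K[x_{k+1},\dots,x_n]$ be generated by the $x_{k+i-1}^{Cq^{a_i}}$ for $2\leq i\leq\max\{j,3\}$. The first two generators are $X^{CQ}$ and $Z^{CQ}$. The equation $\omega g-X^\kappa$ is a form of degree $\kappa$ in $W,X,Z$ with coefficients in $\Lambda_0$, monic in $W$. Division by it shows, for $Q\geq\kappa$, that
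\[
\omega^Q=W^{3CQ}\in(X,Z)^{3CQ-\kappa+1}\Lambda\subseteq(X^{CQ},Z^{CQ})\Lambda.
\]
So $\n\subseteq\mathfrak c\Lambda$, and $A'=\bar A/\mathfrak c\bar A$ is the quotient of $\bar A/\n\bar A$ by boundedly many available elements. It is definable and has the required available elements. It is free of finite positive rank over $\Lambda/\mathfrak c\Lambda$, which is free of rank $\kappa$ over $\K[x_{k+1},\dots,x_n]/\mathfrak c$.
\end{proof}

\begin{corollary}\label{reached}
For $c-1\leq k\leq n-2$, the tuple $(\nu_k,\nu_{k+1};\sigma_k)$ is reached at $x_k$.
\end{corollary}

\begin{proof}
Taking $A=B$ and $C_0=C$ shows that $(1,\dots,1;1)$, with $j=c$, is reached at $x_1$. After $c-2$ applications of Lemma \ref{step}(1), we reach $(1,1;c-1)$ at $x_{c-1}$. This is the case $k=c-1$. The other cases follow from Lemma \ref{step}(2), because $\sigma_k+\nu_k=\sigma_{k+1}=\nu_{k+2}$ for $k\geq c-1$.
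\end{proof}

\section{Attaining the bounds}

Write $t=x_n$. We first combine the three exponents of Corollary \ref{reached} into one nilpotency index.

\begin{lemma}\label{nilpotent}
There are a constant $C_0$ and, for all large $q$, a matrix $\psi$ and a column $h$ of bounded size with short entries such that, over $B$,
\[
t^jh\in\im\psi\iff j\geq q^{\sigma_n}.
\]
Moreover, $h$ generates a submodule of finite length in $\operatorname{coker}\psi$.
\end{lemma}

\begin{proof}
Take the algebra $A$ given by Corollary \ref{reached} for $k=n-2$ and $C=2$. Put
\[
x=x_{n-2},\quad z=x_{n-1},\quad a=q^{\nu_{n-2}},\quad b=q^{\nu_{n-1}},\quad T=t^{q^{\sigma_{n-2}}}.
\]
The elements $x^a,z^b,z^{b/a},T$ are available, so
\[
A'=A/(x-z^{b/a}T,\;x^a-z^{b+1})
\]
is definable. It is free of finite positive rank over the corresponding quotient of $\K[x,z,t]/(x^{2a},z^{2b})$. Substituting for $x$ identifies that quotient with
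\[
\Gamma=\K[z,t]\big/\big(z^b(T^a-z),\;z^{2b}\big).
\]
Since $\nu_{n-2}+\nu_{n-1}+\sigma_{n-2}=\sigma_n$, we obtain
\[
z^b\Gamma\cong\K[z,t]/(T^a-z,\,z^b)\cong\K[t]/(T^{ab})=\K[t]/(t^{q^{\sigma_n}}).
\]
Hence the ideal $\mathfrak a=\{v\in B:vz^b=0\text{ in }A'\}$ has finite colength, and $t^j\in\mathfrak a$ exactly when $j\geq q^{\sigma_n}$. This ideal is definable, because $z^b$ is available and $1$ is among the chosen generators of $A'$. Definition \ref{definable} provides $h$ and $\psi$.
\end{proof}

A large nilpotency index forces solutions with poles of large order. The next lemma turns this order into a degree without adding a variable.

\begin{lemma}\label{invert}
Let $\mathfrak j$ be an ideal of $\K[x_1,\dots,x_{n-1}]$. Let a matrix $\psi$ and a column $h$ over $S$ have $l$ rows and entries of degree at most $\delta$. Suppose that $t^jh\in\im\psi$ modulo $\mathfrak j$ exactly when $j\geq L$. Then there are $\psi',h'$ over $S'=\K[x_1,\dots,x_{n-1},v]$, with $2l$ rows and entries of degree at most $\delta$, such that $\psi'a\equiv h'$ modulo $\mathfrak j$ is solvable and every solution has degree at least $L$.
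\end{lemma}

\begin{proof}
Put $v=t+t^{-1}$, so that $S[t^{-1}]=S'\oplus S't$. In this basis $t$ acts by the companion matrix of $t^2-vt+1$, whose entries have degree at most one. Let $\psi'$ and $h'$ express $\psi$ and $h$ in this basis. Their entries have degree at most $\delta$, and the congruence is solvable because $t$ is invertible in $S[t^{-1}]$. A solution of degree $j$ corresponds to a vector with entries in $t^{-j}S$. Clearing denominators gives $t^jh\in\im\psi$ modulo $\mathfrak j$, so $j\geq L$.
\end{proof}

We pass from modules to ideals as follows. The generators of $\mathfrak q$ form a regular sequence, so $\mathfrak q^l/\mathfrak q^{l+1}$ is free over $B$ on the monomials of degree $l$ in them. As $c\geq2$, there are at least $l$ such monomials. Choosing $l$ of them defines a map $\iota\colon S^l\to\mathfrak q^l$ which embeds $B^l$ in $S/\mathfrak q^{l+1}$. For a matrix $\psi$ with $l$ rows, put
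\[
I(\psi)=\iota(\im\psi)+\mathfrak q^{l+1}.
\]
We take as generators the images of the columns and the monomial generators of $\mathfrak q^{l+1}$. The cokernel of $\psi$ over $B$ embeds in $S/I(\psi)$. In any representation of $\iota(h)$, the coefficients of the columns solve $\psi a\equiv h$ modulo $\mathfrak q$.

\begin{theorem}\label{mainB}
Let $\K$ be any field, $1\leq r\leq n-2$ and $e=(n-r)F_{r+1}+F_r$. Let $f_1,\dots,f_s\in S$ have degree at most $d$, and suppose their homogenizations define a subscheme of $\mathbb{P}^n$ of dimension at most $r$. Every nonzero $f\in(f_1,\dots,f_s)$ satisfies
\[
\rd(f)\leq\deg f+\big((n-r+3)d\big)^{e}.
\]
If $\operatorname{char}\K=p>0$, there is $\gamma=\gamma(n,p)>0$ such that for all $d\geq1$ there are such examples with $\dim S/(f_1,\dots,f_s)=r$, $\deg f\leq d$ and $\rd(f)\geq\gamma\,d^{e}$.
\end{theorem}

\begin{proof}
Take $c=n-r$, so that $e=\sigma_n$. The upper bound follows from Lemma \ref{homog} and Theorem \ref{upper}.

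For the lower bound, apply Lemma \ref{invert} with $\mathfrak j=\mathfrak q$ to the data of Lemma \ref{nilpotent}, and rename $v$ as $x_n$. Let $f_1,\dots,f_s$ be the generators of $I(\psi')$, and let $f=\iota(h')$. All these polynomials have degree at most $C_1q$ for a constant $C_1$, and $\rd(f)\geq q^{e}$. The generators lie in $(x_1,\dots,x_c)$ and include a power of each of $x_1,\dots,x_c$. So their affine and projective zero sets both have dimension $r$.

For large $d$, let $q$ be the largest power of $p$ with $C_1q\leq d$. Then $\rd(f)\geq(d/pC_1)^e$. For the finitely many remaining $d$, take the generators $x_1,\dots,x_c$ and $f=x_1$, and decrease $\gamma$.
\end{proof}

\begin{theorem}\label{mainA}
Let $\K$ be any field, let $n\geq3$, and let $f_1,\dots,f_s\in S^m$ have degree at most $d$. Every nonzero $f\in\sum Sf_i$ satisfies
\[
\rd(f)\leq\deg f+(5md)^{F_{n+1}}.
\]
If $\operatorname{char}\K=p>0$, there is $\gamma=\gamma(n,p)>0$ such that for all $m,d\geq1$ there are examples with $\deg f\leq d$ and $\rd(f)\geq\gamma\,(md)^{F_{n+1}}$.
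\end{theorem}

\begin{proof}
Take $c=2$. The upper bound follows from Lemma \ref{homog} and Theorem \ref{upper}, and holds for $n=1,2$ as well.

For the lower bound we may add zero coordinates to an example. So for $m$ below any fixed constant, the claim follows from Theorem \ref{mainB} with $r=n-2$. For large $m$, let $q\geq d$ and consider the cokernel in Lemma \ref{nilpotent} as an $S$-module. It has a presentation of bounded size with short entries. By adding a generator and a relation, we may assume that $h$ is a basis vector.

For each term $x^\alpha e_i$ in a relation, factor $x^\alpha=\eta_1\cdots\eta_l$ into $l=O(q/d)$ monomials of degree at most $d$. Add generators $e^{(1)},\dots,e^{(l)}$ with relations $e^{(1)}=\eta_1e_i$ and $e^{(j)}=\eta_je^{(j-1)}$, and replace $x^\alpha e_i$ by $e^{(l)}$. This changes neither the module nor the class of $h$. The new presentation has $O(q/d)$ rows and entries of degree at most $d$.

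Lemma \ref{invert} with $\mathfrak j=0$ now gives an example with at most $C_2q/d$ rows, for a constant $C_2$, and with representation degree at least $q^{F_{n+1}}$. Let $q$ be the largest power of $p$ with $C_2q\leq md$. Then $q\geq md/(pC_2)$. So for large $m$ the number $q$ is sufficiently large and at least $d$, and the bound follows.
\end{proof}

The same examples give the optimal exponent in B\'ezout's inequality with embedded components.

\begin{corollary}\label{mainC}
Let $I\subsetneq R$ be generated by forms of degree at most $d$, and let $3\leq k\leq n$. Then $\adeg^k(R/I)\leq(5d)^{F_{k+1}}$. If $\operatorname{char}\K=p>0$, there are such ideals for every $d$ with $\adeg^k(R/I)\geq\gamma\,d^{F_{k+1}}$, where $\gamma=\gamma(k,p)>0$.
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{upper}(1) with $c=2$. Adding variables does not change $\adeg^k$, so for the lower bound assume $n=k$. With $\psi$ as in Lemma \ref{nilpotent}, the ring $S/I(\psi)$ has a finite length submodule of dimension at least $q^{F_{k+1}}$ over $\K$. Let $I$ be generated by the homogenized generators of $I(\psi)$. The points of the affine chart contribute at least $q^{F_{k+1}}$ to $\adeg^k(R/I)$. Choose $q$ as in Theorem \ref{mainB}, and use the ideal of a point for small $d$.
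\end{proof}

\section{The affine case}

Homogenizing the generators of an ideal of Krull dimension $r$ can create components of larger dimension at infinity, and then Theorem \ref{mainB} does not apply. We instead reduce to a linear system in $r$ variables. We assume again that $\K$ is algebraically closed, and use the following bound.

\begin{lemma}[\citet{dfgs}]\label{ci}
Let $g_1,\dots,g_c\in S$ have degree at most $d$, where $d\geq3$, and generate a proper ideal of height $c$. Every $b$ in this ideal can be written as $\sum a_ig_i$ with $\deg a_i\leq\deg b+d^c$.
\end{lemma}

\begin{proof}
See \citet[Theorem 5.1]{dfgs}.
\end{proof}

The reduction rests on the trace formula of \citet{scheja}, which \citet{fgs} applied to the effective Nullstellensatz. We prove the version we need, which allows nonreduced ideals.

\begin{lemma}\label{trace}
Let $\mathfrak g=(g_1,\dots,g_c)$ be as in Lemma \ref{ci}. In general linear coordinates $x=(x_1,\dots,x_c)$, $y=(y_1,\dots,y_r)$, there is a $\K[y]$-linear map $\tau\colon S\to S$ with kernel $\mathfrak g$ such that for all $b\in S$,
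\[
\tau(b)\equiv b\pmod{\mathfrak g},\qquad\deg_x\tau(b)\leq c(d-1),\qquad\deg\tau(b)\leq\deg b+3cd^c.
\]
\end{lemma}

\begin{proof}
The projective closure of $V(\mathfrak g)$ misses the linear space $x_0=y_1=\cdots=y_r=0$. So each component $Y$ projects, in the coordinates $(x_j,y)$, onto a hypersurface of degree at most $\deg Y$ whose equation is monic in $x_j$, with degree in $x_j$ equal to its total degree. Multiply these equations, each raised to the multiplicity of $Y$ in $\mathfrak g$. The product $h_j(x_j,y)$ lies in $\mathfrak g$ because $\mathfrak g$ is unmixed. It has degree at most $d^c$ by B\'ezout's inequality. By Lemma \ref{ci}, the column $h=(h_j)$ equals $a\cdot(g_i)$ for a matrix $a$ with entries of degree at most $2d^c$.

Let $x'$ be a second copy of $x$, and suppress $y$ from the notation. Write
\[
g_i(x)-g_i(x')=\sum_j\theta_{ij}\,(x_j-x_j'),\qquad h_j(x)-h_j(x')=\pi_j\,(x_j-x_j'),
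\]
with $\deg\theta_{ij}\leq d-1$. Over $(S/\mathfrak g)[x']$, both $a(x')\theta$ and $\operatorname{diag}(\pi_j)$ send the column $x-x'$ to $-h(x')$. As $x-x'$ is a regular sequence, corresponding rows of the two matrices differ by combinations of Koszul relations. By Cramer's rule, altering one row by a Koszul relation changes the determinant by an element of $(h(x'))$. Therefore
\begin{equation}\label{det}
\det a(x')\det\theta\equiv\pi_1\cdots\pi_c\pmod{\mathfrak g+(h(x'))}.
\end{equation}

Let $\lambda\colon S[x']\to S$ be the $S$-linear map that reduces modulo the monic polynomials $h_j(x')$ and takes the coefficient of $\prod_j(x_j')^{\deg h_j-1}$. It raises neither the total degree nor the degree in $x$, and $\lambda(\pi_1\cdots\pi_c)=1$. Define
\[
\tau(b)=\lambda\big(b(x')\det a(x')\det\theta\big).
\]
The degree bounds follow. Modulo $\mathfrak g+(h(x'))$ we have $(x_j-x_j')\pi_j\equiv0$, and so $b(x')\prod\pi_j\equiv b(x)\prod\pi_j$. With \eqref{det} this gives $\tau(b)\equiv b$ modulo $\mathfrak g$. Finally $g_i\det a\in(h)$, so $\tau(\mathfrak g)=0$.
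\end{proof}

\begin{theorem}\label{mainD}
Let $\K$ be any field, and let $f_1,\dots,f_s\in S$ have degree at most $d$ and generate an ideal $I$ with $\dim S/I=r$, where $1\leq r\leq n-2$. Every nonzero $f\in I$ satisfies
\[
\rd(f)\leq\deg f+C_n\,d^{\,2(n-r)F_{r+1}},
\]
where $C_n$ depends only on $n$. In positive characteristic, the exponent cannot be replaced by any number less than $(n-r)F_{r+1}+F_r$.
\end{theorem}

\begin{proof}
The last assertion is part of Theorem \ref{mainB}. For the first, assume $d\geq3$ and put $c=n-r$. Choose $c$ general linear combinations of the $f_i$. They generate an ideal $\mathfrak g$ of height $c$; let $\tau$ be as in Lemma \ref{trace}. Its image lies in the free $\K[y]$-module on the monomials $x^\alpha$ with $|\alpha|\leq c(d-1)$, which has rank at most $(cd)^c$.

If $f=\sum b_if_i$, then $f\equiv\sum\tau(b_i)f_i$ modulo $\mathfrak g$. So $\tau(f)$ lies in the $\K[y]$-span of the elements $\tau(x^\alpha f_i)$, whose degrees are $O_n(d^c)$. Lemma \ref{homog} and Theorem \ref{upper}, applied in $r$ variables with no assumption on the codimension, give
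\[
\tau(f)=\sum_{i,\alpha}b_{i\alpha}\,\tau(x^\alpha f_i),\qquad b_{i\alpha}\in\K[y],\quad\deg b_{i\alpha}\leq\deg f+O_n\big(d^{2cF_{r+1}}\big).
\]
The polynomial $f-\sum b_{i\alpha}x^\alpha f_i$ lies in $\ker\tau=\mathfrak g$. Lemma \ref{ci} represents it with an additional degree of at most $d^c+d$.
\end{proof}

\end{document}
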